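\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{esem}[thm]{Example}

\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mk}{\mathcal{M}^{+}_{klt}}
\newcommand{\MKE}{\mathcal{M}_{KE}}
\newcommand{\cE}{\mathcal{E}^{1}(X,\omega,\psi)}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
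\newcommand{\PP}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}

\title{The Kähler-Einstein locus of a Fano manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a klt singularity type of positive mass on a Fano manifold $X$ carries a Kähler-Einstein metric if and only if it is polystable with respect to quasi-monomial valuations. This replaces Trusiani's $\alpha$-invariant criterion by a necessary and sufficient condition. The singularities need not be algebraically approximable and the automorphism group is arbitrary. An example shows that divisorial valuations do not suffice.

We then show that all singularity types with log canonical threshold greater than $\ell\geq1$ carry Kähler-Einstein metrics if and only if $1/\ell+n/\alpha(X)\leq n+1$. In particular all klt types do so exactly when $\alpha(X)\geq 1$, which disproves a conjecture of Trusiani.
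\end{abstract}
{\small\textbf{Keywords:} Kähler-Einstein metrics, prescribed singularities, K-polystability, valuations, alpha-invariants.}

\section{Introduction}
The existence of a Kähler-Einstein (KE) metric on a Fano manifold is decided by K-polystability (\cite{CDS15}, \cite{Ber16}), and this condition can be read on valuations (\cite{Fuj19a}, \cite{Li17}, \cite{Li22}). We prove a valuative criterion of this kind for metrics with arbitrary prescribed singularities.

Let $X$ be a Fano manifold of dimension $n$, let $\omega\in c_1(X)$ be a Kähler form, and let $\mu$ be the smooth probability measure with $\mathrm{Ric}(\mu)=\omega$. For $u\in\PSH:=\PSH(X,\omega)$ put $\omega_u:=\omega+dd^cu$, where $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $\MA(u):=\langle\omega_u^n\rangle$ be the non-pluripolar product (\cite{BEGZ10}), let $V_u$ be its mass, and let $c(u):=\sup\{c\geq 0:e^{-cu}\in L^1(\mu)\}$ be the log canonical threshold. We write $u\preccurlyeq w$ if $u\leq w+C$, and $P[u]:=(\sup\{w\in \PSH: w\preccurlyeq u,\ w\leq0\})^*$. The admissible singularities are
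$$
\cM^+:=\{\psi\in\PSH:\psi=P[\psi],\ V_\psi>0\},\qquad \Mk:=\{\psi\in\cM^+:c(\psi)>1\}.
$$
Following \cite{Tru22}, a \emph{$[\psi]$-KE metric} is a current $\omega_u$ such that $u$ lies in the relative finite energy class $\cE$ and $\MA(u)=e^{-u+C}\mu$ for some $C\in\R$. The \emph{Kähler-Einstein locus} $\MKE\subset\Mk$ consists of the $\psi$ for which such a metric exists.

Trusiani introduced the invariants $\alpha_\omega(\psi)$ and $\tilde\alpha_\omega(\psi)$. They are the suprema of the $\alpha$ for which $\int_Xe^{\alpha(\psi-u)-\psi}d\mu$, respectively $\int_Xe^{-\alpha u}d\mu$, is bounded over all $u\preccurlyeq\psi$ with $\sup_Xu=0$. For $\psi=0$ both equal Tian's invariant $\alpha(X)$ (\cite{Tia87}). The first main theorem of \cite{Tru22} states that $\psi\in\Mk$ belongs to $\MKE$ if
\begin{equation}\label{eq:old}
\alpha_\omega(\psi)>\frac{n}{n+1},\qquad\text{and in particular if}\qquad \frac1{c(\psi)}+\frac n{\alpha(X)}<n+1 .
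\end{equation}
It also gives conditions on $\psi$ that imply $0\in\MKE$. The same paper asks for a characterization of $\MKE$, and asks when $\MKE=\Mk$. We answer both questions.

Let $v$ be a non-trivial quasi-monomial valuation on $X$. It has a log discrepancy $A(v)$, and it assigns a generalized Lelong number $v(u)$ to each $u\in\PSH$ (see \S\ref{ssec:val}). We set
\begin{gather*}
V_\psi(v,s):=\sup\{V_w: w\preccurlyeq\psi,\ v(w)\geq s\}\qquad(\sup\emptyset:=0),\\
S_\psi(v):=\frac1{V_\psi}\int_0^\infty V_\psi(v,s)\,ds,\qquad \beta_\psi(v):=A(v)-S_\psi(v),\qquad \tilde\delta(\psi):=\inf_{v\ \mathrm{divisorial}}\frac{A(v)}{S_\psi(v)}.
\end{gather*}
Thus $\tilde\delta(0)$ is the usual invariant $\delta(X)$ (\cite{FO18}, \cite{BJ20}). Let $G_\psi$ be the group of all $g\in\Aut(X)^\circ$ such that $\psi\circ g-\psi$ is bounded. An algebraic torus $\T\simeq(\C^*)^r\subset \Aut(X)$ and a vector $\xi\in\R^r\setminus\{0\}$ define a weight valuation $\wt_\xi$. We call it a \emph{$\psi$-product valuation} if $\T\subset G_\psi$.

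\begin{defn}
We say that $\psi\in\Mk$ is \emph{polystable} if $\beta_\psi(v)\geq0$ for every non-trivial quasi-monomial valuation $v$, and equality holds only for $\psi$-product valuations.
\end{defn}

In the next statement $D$ is the $\psi$-relative Ding functional, $J$ is the $\psi$-relative $J$-functional, and $g^\star$ is the natural action of $g$ on potentials (see \S\ref{sec:prelim}).

\begin{theorem}\label{thmA}
Let $X$ be a Fano manifold and let $\psi\in\Mk$. The following are equivalent:
\begin{itemize}
\item[i)] $\psi\in\MKE$;
\item[ii)] $\psi$ is polystable;
\item[iii)] $D$ is $G_\psi$-invariant, and there are $\epsilon,C>0$ such that $D(u)\geq\epsilon\inf_{g\in G_\psi}J(g^\star u)-C$ for all $u\in\cE$.
\end{itemize}
They hold if $\tilde\delta(\psi)>1$. If $G_\psi=\{\mathrm{Id}\}$, they are equivalent to $\tilde\delta(\psi)>1$.
\end{theorem}

The criterion (\ref{eq:old}) follows from Theorem \ref{thmA} in a few lines (Remark \ref{rem:old}). Our second result shows that the threshold for $c(\psi)$ in (\ref{eq:old}) is optimal on \emph{every} Fano manifold.

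\begin{theorem}\label{thmB}
Let $X$ be a Fano manifold of dimension $n$.
\begin{itemize}
\item[i)] For every real number $\ell\geq1$,
$$
\{\psi\in\cM^+:c(\psi)>\ell\}\subset\MKE\quad\Longleftrightarrow\quad\frac1\ell+\frac n{\alpha(X)}\leq n+1 .
$$
If the inclusion fails, it fails for some $\psi$ of algebraic singularity type.
\item[ii)] $\MKE=\Mk$ if and only if $\alpha(X)\geq1$.
\item[iii)] If $\alpha(X)<\frac n{n+1}$, there is $\psi\in\Mk\setminus\MKE$ all of whose Lelong numbers vanish.
\end{itemize}
\end{theorem}

It was conjectured in \cite{Tru22} that $\MKE=\Mk$ whenever $X$ is KE and $\Aut(X)$ is finite. By Theorem \ref{thmB} this is false for every smooth cubic surface (\cite{Tia90}, \cite{Che08}). In each dimension $n\geq2$ it fails even for singularities with zero Lelong numbers. Indeed, the quintic del Pezzo surface and the Fermat hypersurfaces of degree $n\geq3$ in $\PP^{n+1}$ are KE (\cite{Tia90}, \cite{Tia87}), have finite automorphism groups, and satisfy $\alpha(X)\leq\frac12$.

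What remains true of the conjecture involves the mass. The mass also governs the passage from singular to genuine KE metrics.

\begin{corollary}\label{corC}
Let $\psi\in\Mk$ and $\rho:=V_\psi/V_0$.
\begin{itemize}
\item[i)] If $\rho\,\delta(X)>1$, then $\psi\in\MKE$.
\item[ii)] If $(1-\rho)/\alpha(X)+\rho/\tilde\delta(\psi)<1$, then $0\in\MKE$. Moreover $\tilde\delta(\psi)\geq\tilde\alpha_\omega(\psi)$.
\item[iii)] If $\tilde\alpha_\omega(\psi)>1$ and $\rho\geq1-\big(\frac n{n+1}\big)^n$, for instance if $\rho\geq 1-1/e$, then $0\in\MKE$.
\end{itemize}
\end{corollary}

For comparison, one of the criteria of \cite{Tru22} requires $\rho>1-\alpha^2$ and $\tilde\alpha_\omega(\psi)>1+\alpha$ for some $0<\alpha<\alpha(X)$. This is a special case of (ii). Condition (iii) does not involve $\alpha(X)$.

\subsection{About the assumptions}
Theorem \ref{thmA} only assumes $\psi\in\Mk$, which is necessary for existence. Quasi-monomial valuations cannot be replaced by divisorial ones in the definition of polystability (Example \ref{ex:div}). The first inequality in (\ref{eq:old}) has to be strict (Example \ref{ex:border}), in contrast with Fujita's theorem for $\psi=0$ (\cite{Fuj19b}). Theorem \ref{thmB} does not decide the case of equality in the second inequality of (\ref{eq:old}); there one has to apply Theorem \ref{thmA}.

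\subsection{Related works}
For log Fano pairs the correspondence between KE metrics and polystability is known (\cite{Ber16}, \cite{BBJ21}, \cite{Li22}, \cite{LXZ22}). The closest work on prescribed singularities is \cite{Tru24}. There Trusiani defines $\tilde\delta$ for generalized $b$-divisors, identifies $\tilde\delta>1$ with a uniform Ding stability condition, relates it to the existence of a unique KE metric, and uses $\tilde\delta$ to characterize uniform K-stability of $X$. A $b$-divisor only records Lelong numbers, so by Theorem \ref{thmB}.(iii) no invariant of $b$-divisors describes all of $\MKE$. This is why $S_\psi$ is defined here through non-pluripolar masses.

For potentials with minimal singularities in big classes, Darvas and Zhang proved that $\delta>1$ implies existence (\cite{DZ24}, \cite{DZ26}), and the converse for positive twists is completed in \cite{LSWZ26}. Prescribed singularities and non-trivial automorphism groups are both proposed as further directions in \cite{DZ24}.

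Proposition \ref{prop:key} below builds on the test curves of Ross and Witt Nyström (\cite{RWN14}) and on their use in \cite{DZ24}. The idea of applying Demailly-Kollár semicontinuity to Legendre transforms of geodesic segments appears in \cite{DZ26}. We work directly with rooftop envelopes and their contact sets, so no theory of geodesics in $\cE$ is needed. We also obtain a lower bound for the valuation on the limit potential, and this bound is what handles automorphisms. The implication (i)$\Rightarrow$(ii) follows the strategy of \cite{Ber16}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} recalls the results we use. Section \ref{sec:S} studies $S_\psi$. Theorem \ref{thmA} is proved in Section \ref{sec:A}. Section \ref{sec:B} contains the proofs of Theorem \ref{thmB} and Corollary \ref{corC}, and the examples.

\section{Preliminaries}\label{sec:prelim}
The weak topology on $\PSH$ is the $L^1$-topology. Recall that $u\mapsto\sup_Xu$ is continuous and that $\{\sup_Xu=0\}$ is compact. By \cite{DK01}, $c(\cdot)$ is lower semicontinuous, and $e^{-u_j}\to e^{-u}$ in $L^1$ if $u_j\to u$ and $c(u)>1$. By \cite{GZ15}, $e^{-u}\in L^1$ if and only if $c(u)>1$.

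\subsection{Envelopes and energy}
Let $P(u,w)$ be the largest $\omega$-psh function below $\min(u,w)$. We use the following facts.
\begin{itemize}
\item[(P1)] (\cite{WN19}, \cite{DDNL18}) If $u\preccurlyeq w$ then $V_u\leq V_w$. One has $V_{P[u]}=V_u$, and $P[u]\in\cM^+$ if $V_u>0$. If $\psi\in\cM^+$ and $u\preccurlyeq\psi$, then $\sup_X(u-\psi)=\sup_Xu$, and $V_u=V_\psi$ if and only if $P[u]=\psi$.
\item[(P2)] (\cite[Lemma 3.7]{DDNL18}) If $p=P(u,w)\not\equiv-\infty$, then $\MA(p)\leq\mathbf 1_{\{p=u\}}\MA(u)+\mathbf 1_{\{p=w\}}\MA(w)$. In particular $\MA(\psi)\leq\mathbf 1_{\{\psi=0\}}\omega^n$ for $\psi\in\cM^+$, since $\psi=P(\psi+1,0)$.
\item[(P3)] (\cite{DNT21}) If $u\leq0$, then $\MA(u)=\omega^n$ on $\{u=0\}$.
\item[(P4)] (\cite[Lemma 4.3]{DDNL21}) If $w\leq u$, $b>1$ and $V_w>(1-b^{-n})V_u$, there is $h\in\PSH$ with $h+(b-1)u\leq bw$.
\item[(P5)] (\cite[\S5]{DDNL21}) If $V_u+V_w>V_0$, then $P(u,w)\not\equiv-\infty$ and $V_{P(u,w)}\geq V_u+V_w-V_0$.
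\end{itemize}

Fix $\psi\in\Mk$. Let $E$ be the $\psi$-relative energy divided by $V_\psi$. It satisfies $E(\psi)=0$ and is continuous along decreasing sequences in $\cE$. If $u-\psi$ and $w-\psi$ are bounded, then (\cite{DDNL18}, \cite{DDNL23})
\begin{equation}\label{eq:E}
E(u)-E(w)=\frac1{(n+1)V_\psi}\sum_{k=0}^n\int_X(u-w)\langle\omega_u^k\wedge\omega_w^{n-k}\rangle\geq\frac1{V_\psi}\int_X(u-w)\MA(u).
\end{equation}
On $\cE$ we put
$$
L(u):=-\log\int_Xe^{-u}d\mu,\qquad D(u):=L(u)-E(u),\qquad J(u):=\sup_Xu-E(u)\geq0 .
$$
\begin{itemize}
\item[(P6)] (\cite[\S2.1, \S4]{Tru22}) The sets $\{u\in\cE:\sup_Xu=0,\ J(u)\leq C\}$ are weakly compact and $D$ is finite and lower semicontinuous on them. A minimizer of $D$ on $\cE$ defines a $[\psi]$-KE metric. If $\omega_u$ is a $[\psi]$-KE metric, then $u-\psi$ is bounded.
\end{itemize}
These statements hold for all $\psi\in\Mk$. In particular $D$ is bounded below wherever $J$ is bounded.

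\subsection{Valuations}\label{ssec:val}
We refer to \cite{BFJ08}, \cite{JM12}, \cite{JM14} and \cite[Appendix B]{BBJ21}. A non-trivial \emph{quasi-monomial valuation} $v$ is given by the following data. One has a birational morphism $\pi:Y\to X$ from a smooth variety, not necessarily complete, which is an open embedding outside a simple normal crossing divisor $F_1+\dots+F_r$. The intersection $\bigcap F_i$ is non-empty and irreducible, and one has weights $a_1,\dots,a_r>0$. Take coordinates $z$ centered at a point of $\bigcap F_i$, defined near the closed unit polydisc, with $F_i=\{z_i=0\}$. Then
$$
v\Big(\sum_k c_kz^k\Big)=\min\Big\{\sum_{i\leq r}a_ik_i:c_k\neq0\Big\},\qquad A(v)=\sum_{i\leq r}a_i(1+\ord_{F_i}K_{Y/X}).
$$
If the weights are rational, $v$ is \emph{divisorial}, that is, a multiple of $\ord_F$ for a prime divisor $F$ over $X$. From now on $v$ always denotes a non-trivial quasi-monomial valuation.

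For $t\geq0$ consider the open set
$$
B_t:=\pi\big(\{0<|z_i|^2<e^{-a_it}\text{ for }i\leq r,\ \ |z_i|<1\text{ for }i>r\}\big).
$$
The Kiselman number of $u\in\PSH$ is $v(u):=-\lim_{t\to\infty}t^{-1}\sup_{B_t}u$. There is a constant $C$, independent of $t$ and $u$, such that
\begin{equation}\label{eq:Bt}
\mu(B_t)\geq C^{-1}e^{-tA(v)},\qquad \sup_{B_t}u\leq\sup_Xu-t\,v(u)+C .
\end{equation}
The first bound is a change of variables. The second holds because $\sup_{B_t}$ of a psh function is convex in $t$.

The function $u\mapsto v(u)$ is affine and non-increasing for $\preccurlyeq$. It satisfies $v(\max(u,w))=\min(v(u),v(w))$, and $v(\frac1m\log|\sigma|^2)=v(\sigma)/m$ for $\sigma\in H^0(X,-mK_X)$, the norm being induced by $\mu$. By (\ref{eq:Bt}) it is upper semicontinuous. Hence it is bounded on $\PSH$ and continuous along increasing sequences, and $v(P[u])=v(u)$. Finally, with $\mathcal I$ denoting multiplier ideals,
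\begin{equation}\label{eq:val}
v(\mathcal I(mu))\leq m\,v(u)\leq v(\mathcal I(mu))+A(v),\qquad \frac1{c(u)}=\sup_v\frac{v(u)}{A(v)},
\end{equation}
and the supremum may be taken over divisorial valuations.

The next lemma is a consequence of \cite{JM14} and \cite{Xu20}; see \cite[Theorem 5.2]{KK23} for a local version. We recall the argument.

\begin{lem}\label{lem:lct}
If $c(u)\leq1$, there is $v$ with $v(u)\geq A(v)$.
\end{lem}
\begin{proof}
Choose divisorial $v_j$ with $A(v_j)=1$ and $\liminf v_j(u)\geq1$. Since $v_j(\mathfrak a)\leq1/\mathrm{lct}(\mathfrak a)$ for every non-zero ideal $\mathfrak a$, the $v_j$ have a cluster point $v_0$ among real valuations of $\C(X)$. By lower semicontinuity of the log discrepancy (\cite{JM12}) and by (\ref{eq:val}), $A(v_0)\leq1$ and $v_0(\mathcal I(mu))\geq m-1$ for all $m$.

The graded sequence of ideals $\mathfrak a_k=\{v_0\geq k\}$ has log canonical threshold at most $1$. By \cite[Theorem 1.1]{Xu20}, a finite log canonical threshold of a graded sequence is computed by a quasi-monomial valuation. So there is $v$ with $A(v)\leq1$ and $v(\mathfrak a_k)\geq k$ for all $k$. Then $v\geq v_0$ on ideals, and (\ref{eq:val}) gives $v(u)\geq1\geq A(v)$.
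\end{proof}

\subsection{Automorphisms}
For $g\in\Aut(X)$ and $u\in\PSH$ put $g^\star u:=u\circ g-\log(g^*\mu/\mu)$. Then $\omega_{g^\star u}=g^*\omega_u$ and $L(g^\star u)=L(u)$. By (\ref{eq:E}) and decreasing approximation, $G_\psi$ acts on $\cE$ and
\begin{equation}\label{eq:chi}
E(g^\star u)=E(u)+\chi(g),
\end{equation}
where $\chi(g):=E(g^\star\psi)$ is a homomorphism $G_\psi\to\R$.

Let $\T\simeq(\C^*)^r\subset\Aut(X)$ be an algebraic torus and let $\xi\in\R^r\setminus\{0\}$. There is an invariant Zariski open subset of $X$ equivariantly isomorphic to $\T\times Z$, with $Z$ smooth and affine. One defines $\wt_\xi(\sum_kf_kz^k):=\min\{\langle\xi,k\rangle:f_k\neq0\}$ for $f_k\in\mathcal O(Z)$. The associated flow is $g_t:=(e^{-t\xi_1/2},\dots,e^{-t\xi_r/2})$.

\begin{lem}\label{lem:prod}
The valuation $v=\wt_\xi$ is quasi-monomial. If $v(u)>A(v)$, then $\sup_Xg_t^\star u\to-\infty$ as $t\to+\infty$.
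\end{lem}
\begin{proof}
Replacing $\T$ by the Zariski closure of the flow, we may assume that the $\xi_i$ are linearly independent over $\mathbb Q$. Take generators of the ring of an affine neighbourhood of the center of $v$, and write them as quotients of Laurent polynomials over $\mathcal O(Z)$. Divide each numerator and denominator by the monomial of least weight in the denominator. All monomials now have non-negative weight, and the denominators have non-zero constant term.

Choose a unimodular cone containing $\xi$ on which these finitely many exponents are non-negative. By independence, $\xi$ lies in its interior. In the corresponding coordinates on $\T$ we have $\xi_i>0$, and $\T\times Z\to X$ extends to a morphism near the generic point of $\{0\}\times Z\subset\C^r\times Z$. This presents $v$ as in \S\ref{ssec:val}, with weights $\xi_i$.

In this chart $g_t(B_0)=B_t$, and $g_t^*\mu\geq C^{-1}e^{-tA(v)}\mu$ on $B_0$. By (\ref{eq:Bt}), $g_t^\star u\leq t(A(v)-v(u))+C$ on $B_0$. By compactness, $\sup_Xw\leq\sup_{B_0}w+C$ for all $w\in\PSH$, and the claim follows.
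\end{proof}

\section{The $\psi$-relative expected vanishing order}\label{sec:S}
Fix $\psi\in\cM^+$ and $v$. Put $T=T_\psi(v):=\max\{v(w):w\preccurlyeq\psi\}$. The maximum exists because $\{w\leq\psi:\sup_Xw=0\}$ is compact. If $u-\psi$ is bounded and $0\leq s\leq T$, let
$$
u^{[s]}:=\big(\sup\{w\in\PSH:w\leq u,\ v(w)\geq s\}\big)^*.
$$
By Choquet's lemma and upper semicontinuity, $v(u^{[s]})\geq s$. The functions $u^{[s]}$ decrease with $s$, and $u^{[0]}=u$.

\begin{lem}\label{lem:contact}
$V_\psi(v,s)=V_{u^{[s]}}\leq\MA(u)(\{u^{[s]}=u\})$.
\end{lem}
\begin{proof}
Every $w\preccurlyeq\psi$ with $v(w)\geq s$ satisfies $w\preccurlyeq u^{[s]}$, which gives the equality. By maximality $u^{[s]}=P(u,u^{[s]}+1)$. The set $\{u^{[s]}=u^{[s]}+1\}$ is pluripolar, so (P2) gives the inequality.
\end{proof}

For $\psi=0$ the following estimate is well known (see \cite{Fuj19b}).

\begin{lem}\label{lem:ST}
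$S_\psi(v)\leq\frac1{n+1}v(\psi)+\frac n{n+1}T_\psi(v)$.
\end{lem}
\begin{proof}
Let $v(\psi)<s\leq T$, and suppose that $b>1$ satisfies $V_\psi(v,s)>(1-b^{-n})V_\psi$. By (P4) there is $h\in\PSH$ with $h+(b-1)\psi\leq b\psi^{[s]}$. Then $h\leq\psi$, so
$T\geq v(h)\geq v(\psi)+b(s-v(\psi))$. It follows that
$$
\frac{V_\psi(v,s)}{V_\psi}\leq1-\Big(\frac{s-v(\psi)}{T-v(\psi)}\Big)^n .
$$
The left-hand side equals $1$ for $s\leq v(\psi)$ and $0$ for $s>T$. Integrating in $s$ gives the lemma.
\end{proof}

\begin{rem}\label{rem:old}
If $\alpha_\omega(\psi)>\frac n{n+1}$, then $e^{-(\psi+n\psi^{[T]})/(n+1)}$ is integrable. By (\ref{eq:val}), $v(\psi)+nT<(n+1)A(v)$, so $\beta_\psi(v)>0$. Likewise $v(\psi)\leq A(v)/c(\psi)$ and $T\leq A(v)/\alpha(X)$, so the second condition in (\ref{eq:old}) also gives $\beta_\psi(v)>0$. Thus Theorem \ref{thmA} implies (\ref{eq:old}).
\end{rem}

\section{$[\psi]$-KE metrics and polystability}\label{sec:A}
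Throughout this section $\psi\in\Mk$.

\subsection{From potentials to valuations}

\begin{lem}\label{lem:energy}
Let $u\leq\psi$ with $u-\psi$ bounded, and put $p_s:=P(\psi,u+s)$. Then
$$
\int_0^\infty\Big(1-\frac{\MA(\psi)(\{p_s=\psi\})}{V_\psi}\Big)ds\leq-E(u).
$$
\end{lem}
\begin{proof}
Denote the integrand by $f(s)$; it is non-increasing. We have $p_0=u$, and $p_s=\psi$ for large $s$. By (P2), $\MA(p_s)$ gives mass at least $V_\psi f(s)$ to $\{p_s=u+s\}$. For $0\leq s'<s$ we have $p_s\geq p_{s'}$ everywhere, and $p_s\geq p_{s'}+s-s'$ on that set. Hence (\ref{eq:E}) gives $E(p_s)-E(p_{s'})\geq(s-s')f(s)$. Sum over a partition and let its mesh tend to $0$.
\end{proof}

\begin{prop}\label{prop:key}
Let $u_j\in\cE$ satisfy $\sup_Xu_j=0$, $u_j\to w$ weakly and $l_j:=J(u_j)\to\infty$. Assume that $\limsup_jD(u_j)/l_j\leq1-\kappa$ for some $\kappa\geq1$. Then there is a quasi-monomial valuation $v$ such that
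$$
\beta_\psi(v)\leq1-\kappa\qquad\text{and}\qquad v(w)\geq A(v)+\kappa .
$$
\end{prop}
\begin{proof}
\textbf{Step 1: a concave family of potentials.}
Replacing $u_j$ by $\max(u_j,\psi-k_j)$ with $k_j$ large, we may assume that each $u_j-\psi$ is bounded. For $\tau\geq0$ put
$$
w_{j,\tau}:=P(\psi,u_j+\tau l_j).
$$
This family is non-decreasing and concave in $\tau$, and $u_j=w_{j,0}\leq w_{j,\tau}\leq\psi$. After passing to a subsequence, $w_{j,\tau}\to w_\tau$ weakly for every $\tau$ in the countable dense set $Q:=\kappa\mathbb Q_{\geq0}$. The family $(w_\tau)_{\tau\in Q}$ is non-decreasing and concave, and $w=w_0\leq w_\tau\leq\psi$.

\textbf{Step 2: the masses.}
Put $m_j(\tau):=\MA(\psi)(\{w_{j,\tau}=\psi\})/V_\psi$ and $m:=\limsup_jm_j$. These are non-decreasing functions from $[0,\infty)$ to $[0,1]$. Since $l_j=-E(u_j)$, Lemma \ref{lem:energy} and Fatou's lemma give
\begin{equation}\label{eq:m}
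\int_0^\infty(1-m(\tau))\,d\tau\leq1 .
\end{equation}
Let $\tau\in Q$. We have $\limsup_jw_{j,\tau}\leq w_\tau\leq0$ at every point. So $w_\tau$ vanishes wherever infinitely many $w_{j,\tau}$ do. By (P3) and (P2),
\begin{equation}\label{eq:mass}
V_{w_\tau}\geq\int_{\{w_\tau=0\}}\omega^n\geq\limsup_j\int_{\{w_{j,\tau}=0\}}\omega^n\geq V_\psi\,m(\tau).
\end{equation}
By (\ref{eq:m}), $m(\tau)\to1$ as $\tau\to\infty$. Thus $w_\infty:=(\sup_\tau w_\tau)^*$ has mass $V_\psi$, and $P[w_\infty]=\psi$ by (P1). Hence, for every $v$,
\begin{equation}\label{eq:lim}
\lim_{\tau\to\infty}v(w_\tau)=v(w_\infty)=v(\psi)<A(v).
\end{equation}

\textbf{Step 3: $c(w_\kappa)\leq1$.}
The hypothesis says that $-L(u_j)\geq(\kappa-o(1))l_j$. For $\tau\in Q$ with $\tau<\kappa$ we get
$$
\int_Xe^{-w_{j,\tau}}d\mu\geq e^{-\tau l_j-L(u_j)}\longrightarrow\infty ,
$$
so $c(w_\tau)\leq1$ by \cite{DK01}. By concavity $\frac\tau\kappa w_\kappa+(1-\frac\tau\kappa)w_0\leq w_\tau\leq w_\kappa$. Therefore $w_\tau\to w_\kappa$ as $\tau\nearrow\kappa$, and $c(w_\kappa)\leq1$ by lower semicontinuity.

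\textbf{Step 4: the valuation.}
Lemma \ref{lem:lct} gives $v$ with $v(w_\kappa)\geq A(v)$. The function $\tau\mapsto v(w_\tau)$ is convex on $Q$, so it has a supporting line at $\kappa$. That is, $v(w_\tau)\geq A(v)+p(\kappa-\tau)$ for some $p\in\R$ and all $\tau\in Q$. By (\ref{eq:lim}), $p>0$. Replacing $v$ by $v/p$ we obtain
$$
v(w_\tau)\geq A(v)+\kappa-\tau\qquad(\tau\in Q).
$$
The case $\tau=0$ is the second assertion. By (\ref{eq:mass}), $V_\psi(v,A(v)+\kappa-\tau)\geq V_\psi\,m(\tau)$ for $\tau\in Q$. Both sides are monotone, so this holds for almost every $\tau$. Using (\ref{eq:m}),
$$
S_\psi(v)\geq\int_0^{A(v)+\kappa}m(\tau)\,d\tau\geq A(v)+\kappa-1,
$$
which is the first assertion.
\end{proof}

\subsection{Polystability implies existence}

\begin{proof}[Proof of (ii)$\Rightarrow$(iii)$\Rightarrow$(i) in Theorem \ref{thmA}]
\textbf{Step 1: (ii) implies that $D$ is invariant.}
By (\ref{eq:chi}) we must show that $\chi=0$. Otherwise choose $g\in G_\psi$ with $\chi(g)>0$, and put $u_j:=(g^j)^\star\psi-\sup_X(g^j)^\star\psi$. Then $D(u_j)=D(\psi)-j\chi(g)\to-\infty$, so $J(u_j)\to\infty$ by (P6). On the other hand $|(g^j)^\star\psi-\psi|\leq jM$ with $M:=\|g^\star\psi-\psi\|_\infty$, so $J(u_j)\leq2jM$. Proposition \ref{prop:key} applies to a subsequence with $\kappa=1+\chi(g)/(2M)$. It gives $v$ with $\beta_\psi(v)<0$, contradicting (ii).

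\textbf{Step 2: (ii) implies the inequality in (iii).}
Suppose not. Then there are $u_j\in\cE$ with
$$
D(u_j)\leq\frac1j\inf_{g\in G_\psi}J(g^\star u_j)-j .
$$
By Step 1 we may move $u_j$ in its orbit and add a constant, so that $\sup_Xu_j=0$ and $J(u_j)\leq J(g^\star u_j)+1$ for all $g\in G_\psi$. Since $E$ is invariant, this means $\sup_Xg^\star u_j\geq-1$. Passing to a subsequence, $u_j\to w$ weakly, and
\begin{equation}\label{eq:centered}
\sup_Xg^\star w\geq-1\qquad\text{for all }g\in G_\psi .
\end{equation}
By (P6), $J(u_j)\to\infty$. Proposition \ref{prop:key} with $\kappa=1$ gives $v$ with $\beta_\psi(v)\leq0$ and $v(w)>A(v)$. By (ii), $v$ is a $\psi$-product valuation. Now Lemma \ref{lem:prod} contradicts (\ref{eq:centered}).

\textbf{Step 3: (iii) implies (i).}
By (iii), $D$ has a minimizing sequence with $\sup_Xu_j=0$ and $J(u_j)$ bounded. By (P6), a limit point minimizes $D$ and defines a $[\psi]$-KE metric.
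\end{proof}

\subsection{Existence implies polystability}
We need Berndtsson's convexity theorem together with its equality case.

\begin{thm}[\cite{Bern15}, \cite{LSWZ26}]\label{thm:Bern}
Let $U$ be an $\omega$-psh function on $X\times\{\re\zeta>0\}$ whose slices $U_t$ depend only on $t=\re\zeta$ and satisfy $e^{-U_t}\in L^1$. Then $t\mapsto L(U_t)$ is convex. If it is affine, there is a holomorphic homomorphism $\C\ni\zeta\mapsto g_\zeta\in\Aut(X)$ such that $g_\zeta^*\omega_{U_{t+\re\zeta}}=\omega_{U_t}$ whenever $t>0$ and $t+\re\zeta>0$.
\end{thm}

The equality case in this generality is the first main theorem of \cite{LSWZ26}. It provides a holomorphic vector field $\mathcal V$ on $X$ whose sum with $\partial/\partial\zeta$ annihilates the closed real current $\omega+dd^cU$, and $g_\zeta$ is the complex flow of $\mathcal V$. For geodesic segments with $U_t-\psi$ bounded, see also \cite[\S4.2]{Tru22}.

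\begin{proof}[Proof of (i)$\Rightarrow$(ii) in Theorem \ref{thmA}]
Let $\omega_u$ be a $[\psi]$-KE metric with $L(u)=0$. Then $u-\psi$ is bounded and $\nu:=e^{-u}\mu=\MA(u)/V_\psi$. Fix $v$, and write $A=A(v)$ and $T=T_\psi(v)$.

\textbf{Step 1: $\beta_\psi(v)\geq0$.}
On $X\times\{\re\zeta>0\}$ define
$$
U:=\Big(\sup_{0\leq s\leq T}\big(u^{[s]}+s\re\zeta\big)\Big)^*,
$$
and put $U_0:=u$. Then $u\leq U_t\leq u+tT$. So $L(U_t)$ is convex and continuous on $[0,\infty)$, and $L(U_t)/t$ is non-decreasing. By (\ref{eq:Bt}), $U_t\leq C$ on $B_t$, and therefore $L(U_t)\leq tA+C$.

Let $h(x):=\sup\{s\in[0,T]:u^{[s]}(x)=u(x)\}$. Then $U_t\geq u+th$, so $L(U_t)\geq-\log\int_Xe^{-th}d\nu$. Using Lemma \ref{lem:contact},
$$
S_\psi(v)\leq\int_0^T\nu(\{u^{[s]}=u\})\,ds=\int_Xh\,d\nu\leq\lim_{t\to0}\frac{L(U_t)}t\leq\lim_{t\to\infty}\frac{L(U_t)}t\leq A .
$$

From now on assume $\beta_\psi(v)=0$. Then $L(U_t)=tA$, and Theorem \ref{thm:Bern} gives a flow $g_\zeta$. Let $t\to0$ in that theorem and use the invariance of $L$ to determine the additive constant. We get
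\begin{equation}\label{eq:flow}
g_\zeta^\star U_{\re\zeta}=u+A\re\zeta\qquad(\re\zeta\geq0).
\end{equation}

\textbf{Step 2: the flow lies in a torus of $G_\psi$.}
We first show that the closed group $K:=\{g\in\Aut(X):g^\star u=u\}$ is compact. Since $e^{-u}\in L^p$ for some $p>1$, every $w\in\PSH$ is $\nu$-integrable, and $\sup_Xw\leq\int_Xw\,d\nu+C$. Each $g\in K$ preserves $\nu$ and satisfies $g^\star0=u-u\circ g$. Hence $\int_Xg^\star0\,d\nu=0$ and $g^\star0\leq C$. Applying this to $g^{-1}$ as well gives $|\log(g^*\mu/\mu)|\leq C$. So $K$ is a bounded subgroup of $GL(H^0(X,-mK_X))$. For large $m$ the latter contains $\Aut(X)$ as a closed algebraic subgroup, and compactness follows.

By (\ref{eq:flow}), the closure of $\{g_{i\theta}\}_{\theta\in\R}$ is a compact torus in $K$. Let $\T\simeq(\C^*)^r\subset\Aut(X)^\circ$ be its complexification. Then $g_t=(e^{-t\xi_i/2})_i$ for some $\xi\in\R^r$.

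Let $\eta\in\R^r$ and $k_\zeta:=(e^{\zeta\eta_i})_i$. For each $x$ the function $\zeta\mapsto k_\zeta^\star u(x)$ is subharmonic or identically $-\infty$. It depends only on $t=\re\zeta$ and is at most $\sup_Xu+C|t|$. A convex function on $\R$ with such a bound is $C$-Lipschitz. Thus $k_t^\star u-u$ is bounded, and $\T\subset G_\psi$.

\textbf{Step 3: $v=\wt_\xi$.}
Let $w\preccurlyeq\psi$. By (\ref{eq:flow}), $g_t^\star w-u=(w-U_t)\circ g_t+tA$. Since $g_t^\star w\preccurlyeq\psi$, (P1) and compactness give
$$
\int_Xg_t^\star w\,d\mu=\sup_X(g_t^\star w-u)+O(1)=\sup_X(w-U_t)+tA+O(1).
$$
We have $w\preccurlyeq u^{[v(w)]}$, and $U_t\leq C$ on $B_t$. Therefore $\sup_{B_t}w-C\leq\sup_X(w-U_t)\leq-t\,v(w)+C$, and
\begin{equation}\label{eq:slope}
\lim_{t\to\infty}\frac1t\int_Xg_t^\star w\,d\mu=A-v(w).
\end{equation}
By (P4) applied to $\psi\leq0$, there are $b>1$ and $h'\in\PSH$ with $h'\leq b\psi$. For every non-zero $\sigma\in H^0(X,-mK_X)$ we may then take $w=b^{-1}h'+(1-b^{-1})\frac1m\log|\sigma|^2$ in (\ref{eq:slope}). Subtracting the identities for two sections $\sigma,\sigma'$ gives
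$$
v(\sigma/\sigma')=-\lim_{t\to\infty}\frac1t\int_X\big(\log|g_t^*\sigma|^2-\log|g_t^*\sigma'|^2\big)d\mu .
$$
For any norm on $H^0(X,-mK_X)$ one has $\int_X\log|g_t^*\sigma|^2d\mu=\log\|g_t^*\sigma\|^2+O(1)$. Decomposing $\sigma$ and $\sigma'$ into weight vectors of $\T$, we see that the right-hand side equals $\wt_\xi(\sigma/\sigma')$. Every non-zero rational function has this form. Hence $\xi\neq0$ and $v=\wt_\xi$ is a $\psi$-product valuation.
\end{proof}

\subsection{The uniform case}

\begin{proof}[End of the proof of Theorem \ref{thmA}]
Given $v$, increase its weights slightly to rational numbers. This produces divisorial valuations $v'$ with $v'\geq v$ on $\PSH$, hence $S_\psi(v')\geq S_\psi(v)$, and with $A(v')$ arbitrarily close to $A(v)$. So $S_\psi(v)\leq A(v)/\tilde\delta(\psi)$ for all $v$, and $\tilde\delta(\psi)>1$ implies (ii).

Conversely assume (iii) and $G_\psi=\{\mathrm{Id}\}$. We may take $\epsilon<1$, and then $L\geq(1-\epsilon)E+\epsilon\sup_X-C$. Fix $v$, $t>0$ and $N\geq 1$. Put $T=T_\psi(v)$, $s_k:=kT/N$ and
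$$
W_k:=\max_{0\leq i\leq k}\big(\psi^{[s_i]}+ts_i\big)\qquad(0\leq k\leq N).
$$
Then $W_0=\psi$ and $\psi\leq W_k\leq\psi+ts_k$. Moreover $W_k=ts_k$ on $\{\psi^{[s_k]}=0\}$. By Lemma \ref{lem:contact} and (P2), this set has $\omega^n$-measure at least $V_\psi(v,s_k)$. So (\ref{eq:E}) and (P3) give
$$
E(W_k)-E(W_{k-1})\geq\frac{tT}{N}\,\frac{V_\psi(v,s_k)}{V_\psi}.
$$
Also $\sup_XW_N=tT$ by (P1), and $L(W_N)\leq tA(v)+C$ by (\ref{eq:Bt}). Letting $t\to\infty$ and then $N\to\infty$ yields $A(v)\geq(1-\epsilon)S_\psi(v)+\epsilon T$. By Lemma \ref{lem:ST} and (\ref{eq:val}),
$$
(n+\epsilon)S_\psi(v)\leq nA(v)+\epsilon\,v(\psi)\leq\big(n+\epsilon/c(\psi)\big)A(v).
$$
Since $c(\psi)>1$, we conclude that $\tilde\delta(\psi)>1$.
\end{proof}

\section{How large is the Kähler-Einstein locus?}\label{sec:B}

\subsection{Proof of Theorem \ref{thmB}}
Call $\theta\in\PSH$ \emph{flat} if $\omega_\theta=0$ outside a closed pluripolar set. If $\sigma\in H^0(X,-kK_X)$ cuts out a smooth divisor, then $\theta=\frac1k\log|\sigma|^2$ is flat and $c(\theta)=k$. The next lemma extends to all dimensions a construction on $\PP^1$ used in \cite[\S3.1]{Tru22}.

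\begin{lem}\label{lem:flat}
There is a flat $\theta\in\PSH$ all of whose Lelong numbers vanish.
\end{lem}
\begin{proof}
Let $\sigma_0,\dots,\sigma_N$ be a basis of $H^0(X,-mK_X)$ with $-mK_X$ very ample, and put $\sigma_\zeta:=\sum_i\zeta^i\sigma_i$. Let $\nu$ be an atomless probability measure on a polar Cantor set $\Sigma\subset\C$. Define
$$
\theta:=\frac1m\int_\Sigma\log|\sigma_\zeta|^2d\nu(\zeta)\in\PSH .
$$
For each $x$ the polynomial $\zeta\mapsto\sigma_\zeta(x)$ is non-zero, so it has finitely many roots. Hence the Lelong number $\frac1m\int_\Sigma\mathrm{mult}_x(\sigma_\zeta)\,d\nu$ of $\theta$ at $x$ is zero.

The current $\omega_\theta$ vanishes outside the closed set $\bigcup_{\zeta\in\Sigma}\{\sigma_\zeta=0\}$. Away from a proper algebraic subset of $X$, the roots are locally holomorphic functions $\zeta_i(x)$. They are non-constant because no $\sigma_\zeta$ vanishes identically. There the closed set equals $\bigcup_i\zeta_i^{-1}(\Sigma)$, so it is pluripolar.
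\end{proof}

\begin{prop}\label{prop:cone}
Let $\varphi,\theta\in\PSH$ be flat, let $0\leq b<a<1$, and put
$$
\phi_0:=b\varphi+(1-b)\theta,\qquad\phi:=\max(\phi_0,a\varphi),\qquad\psi:=P[\phi].
$$
Then $\psi\in\cM^+$, and $S_\psi(v)\geq\frac{b+na}{n+1}\,v(\varphi)$ for every $v$.
\end{prop}
\begin{proof}
By (P1), $V_\psi=V_\phi\geq V_{a\varphi}=(1-a)^nV_0>0$. For $\lambda\in[0,1]$ let $w_\lambda:=(1-\lambda)\phi+\lambda a\varphi$. Then $w_\lambda\leq\phi$ and $v(w_\lambda)\geq(b+\lambda(a-b))v(\varphi)$.

Outside a closed pluripolar set we have $\omega_{\phi_0}=0$, and $h:=a\varphi-\phi_0$ is smooth and psh. With $h^+:=\max(h,0)$ we have there
$$
\omega_\phi=dd^ch^+,\qquad\omega_{w_\lambda}=(1-\lambda)dd^ch^++\lambda\,dd^ch .
$$
The continuous function $h^+-h$ vanishes on the support of $dd^ch^+$. Hence $dd^ch\wedge dd^ch^+=(dd^ch^+)^2$. Expanding the $n$-th power gives
$$
\MA(w_\lambda)=(1-\lambda^n)\MA(\phi)+\lambda^n(dd^ch)^n ,
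$$
so $V_{w_\lambda}\geq(1-\lambda^n)V_\psi$. Therefore $S_\psi(v)\geq\big(b+(a-b)\int_0^1(1-\lambda^n)d\lambda\big)v(\varphi)$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The implication $\Leftarrow$ in (i) is Trusiani's criterion (\ref{eq:old}); see Remark \ref{rem:old}.

Assume $1/\ell+n/\alpha(X)>n+1$. By Demailly's appendix to \cite{CS08}, $\alpha(X)$ is the infimum of $c(\varphi)$ over the flat potentials $\varphi=\frac1m\log|\sigma|^2$ with $0\neq\sigma\in H^0(X,-mK_X)$. Choose such a $\varphi$ for which $\gamma:=c(\varphi)$ satisfies $\gamma/\ell+n>(n+1)\gamma$. In particular $\gamma<1$. Let $v$ be a divisorial valuation computing this threshold, normalized by $v(\varphi)=1$ and $A(v)=\gamma$. Choose rational numbers $0\leq b<a<1$ with
$$
b<\gamma/\ell,\qquad b+na>(n+1)\gamma .
$$
Let $\theta$ be the flat potential of a smooth divisor in $|-kK_X|$, with $k$ so large that $b/\gamma+1/k<1/\ell$. Take $\psi=P[\phi]$ as in Proposition \ref{prop:cone}. Locally $\phi=\frac1N\log(|f_1|^2+|f_2|^2)+O(1)$ with $N\in\mathbb N$ and $f_1,f_2$ holomorphic, so the singularity type is algebraic. Since $\phi_0\preccurlyeq\psi$, (\ref{eq:val}) gives $1/c(\psi)\leq b/\gamma+1/k<1/\ell$. On the other hand $S_\psi(v)>\gamma=A(v)$. So $\psi\notin\MKE$ by Theorem \ref{thmA}. This proves (i), and (ii) is the case $\ell=1$.

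For (iii), choose $\varphi$ with $\gamma<\frac n{n+1}$. Then we may take $b=0$, and we take $\theta$ from Lemma \ref{lem:flat}. Since $\theta\preccurlyeq\psi$, all Lelong numbers of $\psi$ vanish, and $\psi$ is klt by Skoda's theorem. Again $S_\psi(v)>A(v)$.
\end{proof}

\subsection{Proof of Corollary \ref{corC}}
\begin{proof}
By Theorem \ref{thmA} it suffices to prove $\tilde\delta(\psi)>1$ in (i), and $\delta(X)>1$ in (ii) and (iii). Let $v=\ord_F$ be divisorial. Clearly $V_\psi(v,s)\leq V_0(v,s)$, so $\rho S_\psi(v)\leq S_0(v)$. This proves (i).

By (P5),
\begin{equation}\label{eq:diamond}
V_\psi(v,s)\geq V_0(v,s)-(1-\rho)V_0 .
\end{equation}
Integrating over $[0,T_0(v)]$ gives $S_0(v)\leq(1-\rho)T_0(v)+\rho S_\psi(v)$. By (\ref{eq:val}) we have $T_0(v)\leq A(v)/\alpha(X)$ and $S_\psi(v)\leq T_\psi(v)\leq A(v)/\tilde\alpha_\omega(\psi)$. This proves (ii).

By \cite{BEGZ10}, $V_0(v,s)=\mathrm{vol}(-\pi^*K_X-sF)$ on a smooth projective model $\pi:Y\to X$ containing $F$. By \cite{LM09}, this is $n!$ times the volume of the part $\{x_1\geq s\}$ of an Okounkov body of $-\pi^*K_X$. Thus $S_0(v)$ is the first coordinate of the barycenter of that body. Grünbaum's inequality (\cite{Gru60}) says that a half-space containing the barycenter of a convex body in $\R^n$ contains at least the fraction $(\frac n{n+1})^n$ of its volume. Hence $V_0(v,s)>(\frac n{n+1})^nV_0$ for $s<S_0(v)$. Under the assumptions of (iii), (\ref{eq:diamond}) then gives $V_\psi(v,s)>0$. So $S_0(v)\leq T_\psi(v)\leq A(v)/\tilde\alpha_\omega(\psi)$, and $\delta(X)\geq\tilde\alpha_\omega(\psi)>1$.
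\end{proof}

\subsection{Two examples}
Let $\varphi=\sum_kc_k\varphi_k$ be a finite or countable convex combination of potentials with $\sup_X\varphi_k=0$ and $\omega_{\varphi_k}=[\Delta_k]$, where the $\Delta_k$ are effective $\mathbb Q$-divisors. A tail of the series is a small multiple of an $\omega$-psh function. Hence $v(\varphi)=\sum_kc_kv(\Delta_k)$, and every non-pluripolar product involving $\omega_\varphi$ vanishes.

Let $0<t<1$ and $\psi:=P[t\varphi]$. By Siu's decomposition, $w\preccurlyeq\psi$ if and only if $w=t\varphi+(1-t)w'$ with $w'\in\PSH$. In that case $V_w=(1-t)^nV_{w'}$. Therefore
\begin{equation}\label{eq:beta}
\beta_\psi(v)=t\big(A(v)-v(\varphi)\big)+(1-t)\beta_0(v).
\end{equation}
A torus in $G_\psi$ preserves each component of each $\Delta_k$ with $c_k>0$. On $\PP^n$ we have $\beta_0\geq0$, with equality for toric valuations, because the anticanonical polytope has barycenter $0$.

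\begin{esem}[Divisorial valuations do not suffice]\label{ex:div}
Let $X=\PP^2$, with toric boundary $\Delta_0$, and let $\xi=(1,\sqrt2)$. For each $k\in\mathbb Z^2$ with $\langle\xi,k\rangle>0$ put $\Delta_k:=\Delta_0+\epsilon_k\,\mathrm{div}(1+z^k)$, where $\epsilon_k>0$ is rational and so small that $\Delta_k\geq0$. The pair $(X,\Delta_k)$ degenerates to $(X,\Delta_0)$ under a one-parameter subgroup, so it is log canonical. Take all the $c_k$, including $c_0$, positive, and take $t=\frac12$. Then $v(\varphi)\leq A(v)$ for all $v$, so $\psi\in\Mk$.

Equality $v(\varphi)=A(v)$ forces $v(\Delta_0)=A(v)$, so $v=\wt_\eta$ is toric. For such $v$ we have $v(\Delta_k)=A(v)+\epsilon_k\min(0,\langle\eta,k\rangle)$. Hence equality holds exactly when $\eta\in\R_{>0}\,\xi$. By (\ref{eq:beta}), $\beta_\psi(v)>0$ for every divisorial $v$, while $\beta_\psi(\wt_\xi)=0$.

A torus in $G_\psi$ preserves the three coordinate lines and the lines $\{z_1=-1\}$ and $\{z_2=-1\}$, so it is trivial. Thus $\psi$ is not polystable, and $\psi\notin\MKE$.
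\end{esem}

\begin{esem}[The value $\frac n{n+1}$]\label{ex:border}
This example is in the spirit of the singular examples of \cite{LZ19}. Let $X=\PP^n$ with $n\geq2$, let $p\in X$, and let $d=2n+2$. Let $H_1$ be the cone with vertex $p$ over a smooth hypersurface of degree $d$ in $\PP^{n-1}$. Let $H_2\not\ni p$ be a smooth hypersurface of degree $d$. Take $\omega_\varphi=[\Delta]$ with $\Delta:=\frac ndH_1+\frac1dH_2$, and $t=1-\frac1{2n}$.

Let $\Gamma\geq0$ be a $\mathbb Q$-divisor of degree $\frac12$, that is, $\Gamma\sim_{\mathbb Q}-\frac n{n+1}(K_X+t\Delta)$. We claim that $(X,t\Delta+\Gamma)$ is log canonical. Away from $p$ its multiplicities are at most $1$. On the blow-up of $p$, the exceptional divisor $F$ has coefficient at most $tn+\frac12-(n-1)=1$. The strict transform restricts to a divisor on $F$ with multiplicities at most $\frac nd+\frac12\leq1$. The claim follows by inversion of adjunction.

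Taking $\Gamma$ proportional to $\Delta$ shows that $\psi\in\Mk$. By \cite[\S4.1]{Tru22}, $\alpha_\omega(\psi)$ is the log $\alpha$-invariant of $(X,t\Delta)$, so $\alpha_\omega(\psi)\geq\frac n{n+1}$. However (\ref{eq:beta}) gives $\beta_\psi(\ord_p)=0$, and no non-trivial torus preserves $H_2$. So $\psi\notin\MKE$, and then $\alpha_\omega(\psi)=\frac n{n+1}$ by (\ref{eq:old}).
\end{esem}

\end{document}
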